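\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\scal}{\mathrm{scal}}
\newcommand{\Div}{\mathrm{div}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\FIK}{\mathrm{FIK}}
\newcommand{\na}{\nabla}
\newcommand{\ep}{\epsilon}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
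\newcommand{\bD}{\mathbf D}
\newcommand{\rE}{\mathbf r_E}

\title{Rigidity and strong uniqueness of formally rigid Ricci shrinkers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a rigidity criterion for noncompact Ricci shrinkers that makes no assumption on the structure of their ends. If a shrinker has bounded curvature and no nontrivial formal deformation, then it is isolated among all complete shrinkers. If it also arises as a tangent flow of a closed Ricci flow, then that tangent flow is unique and the modified flow converges in a fixed gauge. The convergence follows from a Lojasiewicz inequality for the pointed $\cW$-entropy. As an application, we obtain rigidity and strong uniqueness for the products of the Feldman--Ilmanen--Knopf shrinker with $\R^k$ and with $S^m\times\R^k$, $m\ge3$.
\end{abstract}

\tableofcontents

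\section{Introduction}

A \textbf{Ricci shrinker} is a complete connected Riemannian manifold $(M^n,g)$ with a function $f$ such that
\[
\Ric+\na^2f=\frac g2,\qquad (4\pi)^{-n/2}\int_Me^{-f}\,dV_g=1.
\]
Shrinkers generate self-similar solutions of the Ricci flow $\partial_tg=-2\Ric$, and they are the critical points of Perelman's entropy \cite{Per}. By the work of Bamler \cite{Bam2}, the \textbf{tangent flows} at a finite-time singularity of a closed Ricci flow are shrinkers, possibly with a singular set; see also \cite{FLlimit}.

Two questions arise for any given shrinker. Is it \textbf{rigid}, in the sense that a shrinker close to it on a large ball must be isometric to it? If it occurs as a tangent flow, is that tangent flow \textbf{unique}? For compact shrinkers, an obstruction of finite order to the infinitesimal deformations implies rigidity \cite{Kro,LZ}, and uniqueness always holds \cite{SW,CMZ}.

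For noncompact shrinkers, outside the K\"ahler setting, the known results concern two kinds of ends. The first kind is cylindrical. Rigidity of round cylinders is due to Li--Wang \cite{LWcyl} and Colding--Minicozzi \cite{CM25}. It was extended to cylinders over compact Einstein manifolds, under hypotheses on the compact factor, by Li--Zhang \cite{LZ} and Fang--Li \cite{FLrig}. Fang--Li \cite{FL} proved a Lojasiewicz inequality for the pointed $\cW$-entropy near round cylinders and deduced \textbf{strong uniqueness}, that is, convergence in a fixed gauge. This was generalized in \cite{FLgen}, and Li \cite{Li} recently treated all compact Einstein factors. Another approach to round cylinders is given in \cite{BL}.

The second kind of end is asymptotically conical. Here Li--Yan--Zhang proved a rigidity theorem \cite{LYZ1} and strong uniqueness \cite{LYZ2}. Kim--Ozuch \cite{KO} proved rigidity and dynamical stability of the four-dimensional shrinker of Feldman--Ilmanen--Knopf \cite{FIK}, which we denote by $\FIK$.

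Each of these proofs depends on the product or conical structure at infinity. As noted in the introduction of \cite{FLrig}, deformation theory alone has not provided a general rigidity criterion for noncompact shrinkers. For example, none of the results above applies to $\FIK\times\R$. In this paper we prove such a criterion for all shrinkers with bounded curvature.

Fix a noncompact shrinker $(\bar M^n,\bar g,\bar f)$ with bounded curvature, and write $\bar\ga=(\bar g,\bar f)$. Let $\cP$ be the space of smooth tensors each of whose covariant derivatives grows at most polynomially. Set
\[
\Phi(g,f):=\frac g2-\Ric-\na^2f,\qquad \cL:=\Delta_{\bar f}+2\Rm .
\]
The infinitesimal deformations of $\bar\ga$ form the finite-dimensional space of symmetric $2$-tensors
\[
\cJ:=\{b\in\cP\mid \cL b=0,\ \Div_{\bar f}b=0\}.
\]
An element $b\in\cJ$ defines the variation $\iota b:=(b,\frac12\Tr\, b)$ of the pair $\bar\ga$.

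\begin{defn}\label{def:formal}
A \textbf{nontrivial formal deformation} of $\bar\ga$ is a formal power series
\[
\ga_\ep=\bar\ga+\ep^m\iota b+\sum_{j>m}\ep^j\ga_j,\qquad m\ge1,\quad 0\ne b\in\cJ,\quad \ga_j\in\cP,
\]
with $\Phi(\ga_\ep)=0$. If none exists, the shrinker is called \textbf{formally rigid}.
\end{defn}

A formally rigid shrinker has a finite \textbf{order} $K\ge1$ (Lemma \ref{lem:order}). We have $K=1$ if $\cJ=0$. We have $K=2$ if $\cJ\neq0$ and each of its nonzero elements is obstructed at second order. Below, $B_R\subset\bar M$ is the ball of radius $R$ about a minimum point $\bar p$ of $\bar f$, and $[T]_k:=\sum_{i\le k}|\na_{\bar g}^iT|_{\bar g}$.

\begin{thm}[Rigidity]\label{thm:rigid}
Let $(\bar M^n,\bar g,\bar f)$ be a formally rigid shrinker with bounded curvature. There are $R,\ep>0$ with the following property. If a shrinker $(M^n,g,f)$ admits an embedding $\varphi:B_R\to M$ with $[\varphi^*(g,f)-\bar\ga]_2\le\ep$, then it is isometric to $(\bar M,\bar g,\bar f)$.
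\end{thm}

No curvature bound is imposed on $(M,g)$.

Next, let $(M^n,g(t))_{t\in[-T,0)}$ be a closed Ricci flow, and let $z$ be a point at the singular time $0$. Let $\ga^z(s)$, $s=-\log|t|$, be the modified flow based at $z$, and let $W(s)$ be the pointed $\cW$-entropy of $z$ at scale $e^{-s}$. These are recalled in Section \ref{sec:prel}. Denote the entropy of $\bar\ga$ by $\Theta$.

\begin{thm}[Strong uniqueness]\label{thm:unique}
Suppose that one tangent flow at $z$ is generated by a formally rigid shrinker $(\bar M,\bar g,\bar f)$ of order $K$ with bounded curvature. Then every tangent flow at $z$ is generated by this shrinker. Moreover, there is an open embedding $\psi:\bar M\to M$, independent of $s$, such that for all $k$, $R$ and $\alpha<1/(K-1)$,
\[
\sup_{B_R}\,[\psi^*\ga^z(s)-\bar\ga]_k=O(s^{-\alpha})\qquad\text{as } s\to\infty .
\]
If $K=1$, every $\alpha$ is allowed.
\end{thm}

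The flow is not assumed to be of Type I. The rate comes from the following inequality.

\begin{thm}[Lojasiewicz inequality]\label{thm:loja}
In the setting of Theorem \ref{thm:unique}, for every $\beta\in(\frac12,\frac{K+1}{2K})$ there are $C$ and $s_0$ such that, for all large $s$,
\[
0\le\Theta-W(s)\le C\Big(e^{-s}+\int_{s_0}^{s+1}e^{r-s}\,W'(r)\,dr\Big)^{\beta}.
\]
\end{thm}

For $K=2$, the ranges $\beta<3/4$ and $\alpha<1$ are those obtained for round cylinders in \cite{FL}. We verify formal rigidity for the following shrinkers. They are neither asymptotically conical nor cylinders over a compact manifold.

\begin{thm}[Products with the FIK shrinker]\label{thm:fik}
For $k\ge1$ and $m\ge3$, the shrinkers
\[
\FIK\times\R^k,\qquad \FIK\times S^m,\qquad \FIK\times S^m\times\R^k
\]
are formally rigid, and the first two have order $2$. Hence Theorems \ref{thm:rigid}, \ref{thm:unique} and \ref{thm:loja} apply to all of them.
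\end{thm}

Our theorems say nothing about shrinkers that have nontrivial formal deformations. In particular, they do not contain the results of \cite{LYZ2,Li}, which allow such deformations for their respective kinds of ends.

\subsection*{Outline of the Proofs}

We use the central idea of Fang--Li \cite{FL}. The drop of the pointed entropy defines a radius within which $\Phi$ is pointwise small. Contraction and extension are alternated until closeness to the model reaches that radius, and the entropy is then estimated by a Taylor expansion. The alternation itself goes back to \cite{CIM,CM15}. Our task is to carry out both steps without knowing the ends of the model.

\textbf{(A)} Formal reduction. We perform a Lyapunov--Schmidt reduction in formal power series with coefficients in $\cP$, so convergence is never needed. The real Nullstellensatz turns formal rigidity into a polynomial lower bound for the obstruction. Gauge fixing with polynomial growth originates in \cite{CM25}, and jets of finite order were used on cylinders in \cite{FLrig}.

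\textbf{(B)} Contraction. We measure errors in the form $e^{-cR^2}$, where $R$ is the radius of the comparison region. On this scale, polynomial growth costs nothing. A bounded number of linear gauge corrections improves any such error to a definite one.

\textbf{(C)} Extension. We flow for a short fixed time, compare the metrics by Kotschwar's energy method \cite{Kot}, and rescale. The potential is then recovered from its Hessian. Li \cite{Li} also propagates over time blocks by this energy method, with radii that depend on the preceding blocks.

\subsection*{Organization of the Paper}

\begin{itemize}
\item Section \ref{sec:prel} fixes notation and states the known results that we use.
\item Sections \ref{sec:formal} and \ref{sec:contr} carry out (A) and (B).
\item Section \ref{sec:ext} carries out (C) and proves Theorems \ref{thm:rigid} and \ref{thm:loja}.
\item Section \ref{sec:unique} proves Theorem \ref{thm:unique}.
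\item Section \ref{sec:prod} proves Theorem \ref{thm:fik}.
\end{itemize}

\section{Preliminaries}\label{sec:prel}

\subsection*{Weighted Riemannian manifolds}

For a pair $\ga=(g,f)$, set $d\nu_\ga=(4\pi)^{-n/2}e^{-f}dV_g$ and $w=2\Delta f-|\na f|^2+\scal+f-n$. Define
\begin{equation}\label{eq:W}
\cV(\ga)=\int d\nu_\ga,\qquad \cW(\ga)=\int w\,d\nu_\ga=\int(\scal+|\na f|^2+f-n)\,d\nu_\ga .
\end{equation}
For a variation $e=(h,\chi)$, put $Q=\frac12\Tr\, h-\chi$. The weighted Bianchi identity and the first variation formulas are (see \cite[Sections 2 and 4]{FL})
\begin{equation}\label{eq:var}
dw=-2\Div_f\Phi,\qquad D\cV(e)=\int Q\,d\nu_\ga,\qquad D\cW(e)=\int\big(\la\Phi,h\ra+Q(w-1)\big)\,d\nu_\ga .
\end{equation}

\subsection*{The model shrinker}

On the model we omit bars from operators. We write $\bar\nu=\nu_{\bar\ga}$, and $\|\cdot\|$ is the norm of $L^2(\bar\nu)$. The function $F:=\bar f-\Theta-\frac n2$ satisfies
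\begin{equation}\label{eq:F}
\Delta_fF=-F,\qquad \scal+|\na F|^2=F+\tfrac n2,\qquad \scal\ge0 .
\end{equation}
Put $\rho=F+\frac n2+1\ge1$. By \cite{CZ}, the difference $2\sqrt\rho-d(\bar p,\cdot)$ is bounded and $|B_R|\le CR^n$.

All derivatives of $\Rm$ and $\na^2\bar f$ are bounded by Shi's estimates. The injectivity radius has a positive lower bound by noncollapsing \cite{CN}. We fix cutoff functions $\zeta_R$ that are supported in $B_R$, equal $1$ on $B_{R-C}$, and have derivatives bounded independently of $R$.

Let $\cA=\Delta_f+\frac12$ act on vector fields, and let $L_V$ denote the Lie derivative. We use the following standard identities; see \cite{CM25,LZ}:
\begin{gather}
\cA\na u=\na(\Delta_f+1)u,\qquad \Div_fL_V\bar g=\cA V+\na\Div_fV,\qquad \cL L_V\bar g=L_{\cA V}\bar g,\label{eq:comm}\\
2D\Phi(h,\chi)=\cL h-L_{\Div_fh-\na Q}\,\bar g .\label{eq:lin}
\end{gather}
Integration by parts in \eqref{eq:F} gives, for every tensor $T$,
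\begin{equation}\label{eq:hardy}
\|\rho^{1/2}T\|\le C(\|T\|+\|\na T\|).
\end{equation}
Hence $\Delta_f$, $\cA$ and $\cL$ have discrete spectrum. On functions, the nonzero eigenvalues of $-\Delta_f$ are at least $\frac12$, and $\frac12$ occurs only if the shrinker splits off a line \cite{ChZ}. A nonzero parallel vector field $V$ also forces a splitting, because then $V=2\na(V\bar f)$.

The model flow is $\bar g(t)=|t|\theta_t^*\bar g$, $\bar f(t)=\theta_t^*\bar f$ for $t<0$. Here $\theta_t$ is generated by $\na\bar f/|t|$ and $\theta_{-1}=\mathrm{id}$. By \eqref{eq:F},
\begin{equation}\label{eq:spread}
|t|\,\bar f(t)=\bar f+O(1)\qquad\text{for } t\in[-1,-\tfrac12].
\end{equation}

\subsection*{Conventions and results for Ricci flows}

Let $(M,g(t))_{t\in[-T,0)}$ be a closed Ricci flow. A point $z$ at time $0$ determines probability measures $d\nu_t=(4\pi|t|)^{-n/2}e^{-f(t)}dV_{g(t)}$. They are a smooth limit, for $t<0$, of conjugate heat kernels based at points $(x_i,t_i)$ with $t_i\nearrow0$; see \cite{FLlimit}. Define the rescalings
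\[
g_s(t)=e^sg(e^{-s}t),\qquad f_s(t)=f(e^{-s}t),\qquad s\ge\log(2/T).
\]
If the model generates a tangent flow at $z$, then for some $s_i\to\infty$ suitable pullbacks of $(g_{s_i},f_{s_i})$ converge to $(\bar g(t),\bar f(t))$ in $C^\infty_{\rm loc}(\bar M\times(-\infty,0))$ \cite{Bam2,FLlimit}. This is the only form in which we use that hypothesis.

The \textbf{modified flow} $\ga^z(s)=(g^z(s),f^z(s))$ is the pullback of $(g_s(-1),f_s(-1))$ by the flow of $-\na f(t)$. With $W(s)=\cW(\ga^z(s))$, it satisfies
\begin{equation}\label{eq:mrf}
\partial_sg^z=2\Phi,\qquad \partial_sf^z=\Tr\,\Phi,\qquad W'(s)=2\int|\Phi|^2\,d\nu_{\ga^z(s)} .
\end{equation}
The pairs $\ga^z(s)$ have the following properties, with $C$ depending on the flow but not on $s$.
\begin{enumerate}[label=(H\arabic*)]
\item We have $\scal\ge-C$ and $w\le0$ \cite[Section 9]{Per}.
\item There is a point $z_s$ with $f^z(s)\ge\frac19d^2(z_s,\cdot)-C$ \cite[Theorem 7.2]{Bam1}.
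\item Every $1$-Lipschitz function $u$ satisfies $\nu(u\ge\int u\,d\nu+r)\le e^{-r^2/4}$ for $r\ge0$. This follows from the logarithmic Sobolev inequality of \cite{HN} by Herbst's argument.
\end{enumerate}
Property (H3) also holds on every shrinker, by the Bakry--\'Emery inequality.

We use pseudolocality in the following form. There are constants $\ep_0>0$, $\eta_0\in(0,\frac12)$ and $C_0>\sup|\Rm_{\bar g}|+1$, depending only on the model, such that for any embedding $\varphi:B_R\to M$,
\begin{equation}\label{eq:pseudo}
[\varphi^*g(-1)-\bar g]_2\le\ep_0\quad\Longrightarrow\quad |\Rm|\le C_0\ \text{ on }\varphi(B_{R-1})\times[-1,-1+\eta_0].
\end{equation}
This follows from \cite[Theorem 10.3]{Per} for closed flows on $[-1,0)$, and from \cite[Theorem 1.6]{LWheat} for flows generated by arbitrary shrinkers.

By \textbf{interpolation} we mean the following fact. Suppose that all derivatives of a tensor $T$ are bounded on a ball, or a spacetime box, of fixed size and bounded geometry. Then on a smaller concentric ball $|\na^kT|\le C_{k,\sigma}\|T\|_{L^2}^{1-\sigma}$ for every $k$ and $\sigma>0$, where the $L^2$-norm is unweighted.

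\subsection*{Asymptotic notation}

Several statements concern a sequence of radii $R=R_i\to\infty$, whose index we suppress. We write $q\preceq q'$ if $q\le e^{o(R^2)}q'$. For a sequence of tensors $T\in\cP$ and numbers $d>0$, we write
\begin{itemize}
\item $T\in\cO(d)$ if for each $k$ there is a fixed $p$ with $\sup\rho^{-p}|\na^kT|\preceq d$;
\item $T\in\cH(d)$ if $\|\na^kT\|\preceq d$ for each $k$.
\end{itemize}
For a sequence in a fixed finite-dimensional space, both mean $|T|\preceq d$. The following rules follow from \eqref{eq:hardy}, the growth of $\bar f$ and of $|B_R|$, and the Sobolev embedding on unit balls.
\begin{enumerate}[label=(R\arabic*)]
\item $\cO(d)\subset\cH(d)$, $\ \cO(d)*\cO(d')\subset\cO(dd')$, and $\cO(d)*\cH(d')\subset\cH(dd')$.
\item If $T\in\cO(1)$ vanishes on $B_{R-C}$, then $T\in\cH(e^{-R^2/8})$ and $\int|T|\,d\bar\nu\preceq e^{-R^2/4}$.
\item Uniformly on $B_R$, we have $[T]_k\preceq d$ if $T\in\cO(d)$, and $[T]_k\preceq d\,e^{\bar f/2}$ if $T\in\cH(d)$.
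\end{enumerate}
A linear map on $\cP$ is called \textbf{tame} if it takes values in $\cP$ and preserves all the classes $\cO(d)$ and $\cH(d)$. Differential operators with coefficients in $\cP$ are tame. So are the maps $T\mapsto(\int\la T,P_1\ra\,d\bar\nu)P_2$ with $P_1,P_2\in\cP$.

\section{Formal deformations of Ricci shrinkers}\label{sec:formal}

For a self-adjoint operator with discrete spectrum, the exponent $-1$ denotes its Green operator. This is zero on the kernel and is the inverse on the orthogonal complement.

\begin{lem}\label{lem:green}
Let $P=\Delta_f+A$ act on a tensor bundle, where $A$ is a symmetric endomorphism that is bounded together with all its derivatives. Then the $L^2$-eigensections of $P$ belong to $\cP$, and $P^{-1}$ is tame.
\end{lem}

\begin{proof}
Suppose that $U\in W^{1,2}(\bar\nu)$ solves $PU=T$, where $|T|\le m\rho^p$. Let $\Lambda=\sup|A|$. We may assume $p\ge\Lambda+2$. By \eqref{eq:F}, $\Delta_f\rho^p\le-p\rho^p+C_p\rho^{p-1}$. Hence $(\Delta_f+\Lambda)\rho^p\le-\rho^p$ on $\{\rho\ge L\}$ for large $L$.

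Interior estimates give $|U|\le m':=C_L(m+\|U\|)$ on $\{\rho\le L\}$, with $C_L\ge1$. By Kato's inequality, $|U|-m'\rho^p$ is a weak subsolution of $\Delta_f+\Lambda$ on $\{\rho>L\}$. Its positive part $v$ is supported in $\{\rho\ge L\}$, so $\|\na v\|^2\le\Lambda\|v\|^2$. Now \eqref{eq:hardy} gives $L\|v\|^2\le C(1+\Lambda)\|v\|^2$. For large $L$ we conclude that $v=0$, that is,
\[
|U|\le C(m+\|U\|)\rho^p .
\]
If $T\in\cP$, Schauder estimates on balls of radius $c\rho^{-1/2}$ give corresponding polynomial bounds for the derivatives of $U$.

Shifting $A$ by a constant and taking $T=0$ proves the first assertion. In particular, the projection onto $\ker P$ is tame. Since $P^{-1}$ is bounded on $L^2$, the same estimates show that it preserves $\cP$ and $\cO(d)$.

Finally, commuting derivatives and using \eqref{eq:hardy}, we obtain
\[
\|\na^{k+1}U\|^2\le\|\na^kU\|\,\|\Delta_f\na^kU\|\le C_k\|\na^kU\|\Big(\|\na^kT\|+\sum_{j\le k}\|\na^jU\|\Big).
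\]
By induction on $k$, the operator $P^{-1}$ preserves $\cH(d)$.
\end{proof}

Set $\cE(\ga)=(\Phi(\ga),\cV(\ga)-1)$, and let $\bD$ be its linearization at $\bar\ga$. It annihilates the variations $L_V\bar\ga=(L_V\bar g,V\bar f)$ with $V\in\cP$, and the variations $\iota b$ with $b\in\cJ$.

\begin{lem}\label{lem:homotopy}
There are tame maps $\mathbf V$, $\pi$ and $\cR$, with values in vector fields, in $\cJ$ and in variations respectively, such that for all $e\in\cP$,
\begin{equation}\label{eq:homotopy}
e=L_{\mathbf Ve}\bar\ga+\iota\pi e+\cR\bD e,\qquad \cR\bD\cR=\cR .
\end{equation}
\end{lem}

\begin{proof}
Let $e=(h,\chi)$, and write $\bD e=(\frac12T,q)$. Subtracting $L_V\bar\ga$ from $e$ leaves $(T,q)$ unchanged and replaces $Q$ by $Q-\Div_fV$. We first take $V=\na\Delta_f^{-1}Q$, which makes $Q\equiv q$.

Next write $\Div_fh=\na p+X$, where $p=\Delta_f^{-1}\Div_f\Div_fh$ and $\Div_fX=0$. By \eqref{eq:comm}, $\cA$ preserves the orthogonal splitting into gradients and $\Div_f$-free fields. If $Z\in\ker\cA$ is $\Div_f$-free, then $\Div_fL_Z\bar g=0$. So $Z$ is a Killing field, and it is orthogonal to $\Div_fh$ and to $\na p$. It follows that $X\perp\ker\cA$.

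The field $V=\cA^{-1}X$ is therefore $\Div_f$-free and satisfies $\Div_fL_V\bar g=X$. After subtracting $L_V\bar\ga$, we have $Q\equiv q$ and $\Div_fh=\na p$.

Now \eqref{eq:lin} reads $T=\cL h-2\na^2p$. The adjoint of the last identity in \eqref{eq:comm} is $\Div_f\cL=\cA\Div_f$. Hence $\Div_fT=-\na\Delta_fp$, and
\[
p=-\Delta_f^{-2}\Div_f\Div_fT,\qquad h=\cL^{-1}(T+2\na^2p)+h_0,\qquad h_0\in\ker\cL .
\]
Let $\pi e$ be the orthogonal projection of $h_0$ onto $\cJ$. The map $\Div_f$ is injective on the finite-dimensional space $\ker\cL\cap\cJ^\perp$. Thus $h_0-\pi e$ is a tame function of
\[
\Div_fh_0=\na p-\Div_f\cL^{-1}(T+2\na^2p),
\]
and hence of $T$. Since $\chi=\frac12\Tr\,h-q$, the first identity in \eqref{eq:homotopy} holds for some tame map $\cR_0$. Applying $\bD$ to it gives $\bD\cR_0\bD=\bD$. Then $\cR=\cR_0\bD\cR_0$ satisfies both identities.
\end{proof}

Expand $\cE(\bar\ga+y)=\bD y+\mathbf N(y)$ formally, taking integrals coefficient by coefficient. The term $\mathbf N$ is at least quadratic. So the equation
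\[
y(a)=\iota a-\cR\mathbf N(y(a)),\qquad a\in\cJ,
\]
determines a formal power series $y(a)$ with coefficients in $\cP$. Define the \textbf{obstruction}
\[
\Psi(a):=\cE(\bar\ga+y(a))=(1-\bD\cR)\mathbf N(y(a)).
\]
It has no terms of degree less than $2$. Let $y_N$ and $\Psi_N$ denote the truncations to degree at most $N$. By \eqref{eq:homotopy},
\begin{equation}\label{eq:RPsi}
\cR\Psi_N=0\qquad\text{for every }N .
\end{equation}

\begin{lem}\label{lem:order}
If the shrinker is formally rigid, there is an integer $K\ge1$ such that, for every $N\ge K$ and some $c>0$,
\begin{equation}\label{eq:order}
\|\Psi_N(a)\|\ge c|a|^K\qquad\text{for all small }a\in\cJ .
\end{equation}
\end{lem}

The least such $K$ is the \textbf{order} of the shrinker.

\begin{proof}
Let $I\subset\R[[a]]$ be the ideal generated by the series $\mu(\Psi)$, where $\mu$ ranges over the bounded linear functionals on $L^2\times\R$. Suppose that $I$ vanishes on a nonzero formal arc $a(\ep)$ with $a(0)=0$. Then $\bar\ga+y(a(\ep))$ is a nontrivial formal deformation. So $I$ vanishes only on the zero arc.

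We apply the real Nullstellensatz for formal power series (\cite{Mer}; see \cite[Chapter IV]{Ruiz}). It states that if a series $q$ vanishes on every formal arc on which $I$ vanishes, then $q^{2l}+\sum\sigma_j^2\in I$ for some $l\ge1$ and some series $\sigma_j$. For $q=|a|^2$ we obtain a finite relation
\[
|a|^{4l}+\sum\sigma_j^2=\sum c_i\,\mu_i(\Psi),\qquad c_i\in\R[[a]] .
\]
Truncating each series at degree $N\ge4l$ gives $|a|^{4l}\le C\|\Psi_N(a)\|+C|a|^{N+1}$. This proves \eqref{eq:order} with $K=4l$.
\end{proof}

We call $b\in\cJ$ \textbf{obstructed at second order} if there is no $\ga_2\in\cP$ with $\Phi(\bar\ga+\ep\iota b+\ep^2\ga_2)=O(\ep^3)$. Suppose that every $b\ne0$ is obstructed in this sense. Then the equation at order $\ep^{2m}$ in Definition \ref{def:formal} has no solution, so the shrinker is formally rigid. Moreover, $\Psi_2(b)\ne0$ for $b\ne0$, so $K\le2$.

\section{Variations of the \texorpdfstring{$\cW$}{W}-functional near a shrinker}\label{sec:contr}

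In Sections \ref{sec:contr}--\ref{sec:unique}, the model is formally rigid of order $K$. For compactly supported perturbations $\ga$ of $\bar\ga$, define
\[
\cF(\ga):=\cW(\ga)-\Theta-(\Theta-1)(\cV(\ga)-1)=\int(w-\Theta)\,d\nu_\ga+\cV(\ga)-1 .
\]
By \eqref{eq:var},
\begin{equation}\label{eq:DF}
D\cF(e)=\int\big(\la\Phi,h\ra+Q(w-\Theta)\big)\,d\nu_\ga .
\end{equation}
The point of the next proposition is that its conclusions do not involve the constant $c$.

\begin{prop}[Contraction]\label{prop:contr}
Let $R\to\infty$ and $\omega=e^{-R^2/8}$. Let $\ga_*$ be pairs on $\bar M$ with $\ga_*-\bar\ga$ supported in $B_R$. Suppose that, for some $c>0$,
\[
\ga_*-\bar\ga\in\cO(e^{-cR^2}),\qquad \cE(\ga_*)\in\cH(\omega).
\]
Then the following statements hold.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item There are diffeomorphisms $\psi$, equal to the identity outside $B_R$, such that for each fixed $\lambda>1$,
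\[
\sup_{B_{R/\lambda}}[\psi^*\ga_*-\bar\ga]_2\preceq\omega^{1-\lambda^{-2}}+\omega^{1/K}.
\]
\item $|\cF(\ga_*)|\preceq\omega^{1+1/K}$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\varepsilon=e^{-cR^2}$ and $\zeta=\zeta_R$. Fix $N\ge K$ with $\varepsilon^N\le\omega^2$. For $a\in\cJ$ with $|a|\preceq\varepsilon$, set
\[
\ga_a:=\bar\ga+\zeta\,y_N(a).
\]
By (R3), this is a genuine pair for large $R$. Taylor's formula and (R2) give
\begin{equation}\label{eq:Ea}
\cE(\ga_a)-\Psi_N(a)\in\cH(\omega).
\end{equation}

\emph{Step 1: iteration.} Let $\ga$ be a pullback of $\ga_*$ by a diffeomorphism supported in $B_R$. We say that $(\ga,a)$ has accuracy $d$ if
\[
\ga-\bar\ga\in\cO(\varepsilon),\qquad |a|\preceq\varepsilon,\qquad \cE(\ga)\in\cH(\omega),\qquad e:=\ga-\ga_a\in\cH(d).
\]
Thus $(\ga_*,0)$ has accuracy $\varepsilon$. We claim that accuracy $d$ can be improved to $d'=\varepsilon d+\omega$.

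Along the segment from $\ga_a$ to $\ga$, the coefficients of $D\cE$ differ from those of $\bD$ by terms in $\cO(\varepsilon)$. By (R1) and \eqref{eq:Ea},
\begin{equation}\label{eq:De}
\bD e+\Psi_N(a)\in\cH(d').
\end{equation}
Apply $\cR$, and use \eqref{eq:RPsi} and \eqref{eq:homotopy}. With $V=\mathbf Ve$ and $b=\pi e$, we get
\begin{equation}\label{eq:split}
e-L_V\bar\ga-\iota b\in\cH(d'),\qquad V,\,b\in\cO(\varepsilon)\cap\cH(d).
\end{equation}

Let $\psi_t$ be the flow of $-\zeta V$. Every $C^k$-norm of $\zeta V$ is $\preceq\varepsilon$. So pullback by $\psi_t$ preserves the classes $\cO$ and $\cH$, uniformly for $t\in[0,1]$. We have
\[
\psi_1^*\ga=\ga-L_{\zeta V}\ga+\int_0^1(1-t)\,\psi_t^*L_{\zeta V}L_{\zeta V}\ga\,dt .
\]
By (R1), the integral and the term $L_{\zeta V}(\ga-\bar\ga)$ lie in $\cH(\varepsilon d)$. By (R2), $L_{(1-\zeta)V}\bar\ga\in\cH(\omega)$. Therefore
\[
\psi_1^*\ga-\ga+L_V\bar\ga\in\cH(d').
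\]
Since $y_N-\iota$ is a polynomial with no terms of degree less than $2$, we also have
\[
\ga_{a+b}-\ga_a-\iota b\in\cH(d').
\]
Together with \eqref{eq:split}, these show that $(\psi_1^*\ga,a+b)$ has accuracy $d'$.

After $N$ steps, we obtain $\ga=\psi^*\ga_*$ and $a$ with accuracy $\omega$. Then \eqref{eq:De} gives $\|\Psi_N(a)\|\preceq\omega$, and \eqref{eq:order} yields
\begin{equation}\label{eq:a}
|a|\preceq\omega^{1/K}.
\end{equation}
On $B_{R/\lambda}$ we have $e^{\bar f/2}\preceq\omega^{-\lambda^{-2}}$. So (i) follows from (R3) and \eqref{eq:a}.

\emph{Step 2: the entropy.} We now know that $\cE(\ga_a)\in\cH(\omega)$. By the Bianchi identity in \eqref{eq:var} and the Poincar\'e inequality for $\bar\nu$, there is a constant $w_0$ with $\|w(\ga_a)-w_0\|\preceq\omega$. The second formula for $\cF$ then gives $|\cF(\ga_a)-(w_0-\Theta)|\preceq\omega$. Hence
\begin{equation}\label{eq:wa}
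\|w(\ga_a)-\Theta\|\preceq\omega+|\cF(\ga_a)|.
\end{equation}

Let $G$ be the truncation to degree $N$ of the formal series $\cF(\bar\ga+y(a))$. It is a polynomial independent of $R$, with $G(0)=0$. By Taylor's formula, (R2) and the choice of $N$,
\[
|\cF(\ga_a)-G(a)|+|\na_a\cF(\ga_a)-\na G(a)|\preceq\omega^2 .
\]
So \eqref{eq:DF} and \eqref{eq:wa} imply $|\na G(a)|\preceq\omega+|G(a)|$.

The Bochnak--Lojasiewicz inequality \cite{BoL} states that $|G(a)|\le C|a||\na G(a)|$ near $0$ for any analytic function with $G(0)=0$. Since $a$ is exponentially small, we can absorb the term $|a||G(a)|$ and obtain
\[
|\cF(\ga_a)|\preceq|a|\,\omega+\omega^2\preceq\omega^{1+1/K}.
\]

In particular, $\Phi$ and $w-\Theta$ have norm $\preceq\omega$ at $\ga_a$. Since $e\in\cH(\omega)$, the same holds along the segment from $\ga_a$ to $\ga$. Integrating \eqref{eq:DF} along it gives $|\cF(\ga)-\cF(\ga_a)|\preceq\omega^2$. As $\cF(\ga)=\cF(\ga_*)$, this proves (ii).
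\end{proof}

\section{Lojasiewicz inequality and rigidity}\label{sec:ext}

In this section, $(g(t),f(t))$ is either the fixed closed flow of Section \ref{sec:prel} or the self-similar flow of an arbitrary $n$-dimensional shrinker. In the second case $\Phi=0$, the function $W$ is constant, and all constants below are independent of that shrinker.

\subsection*{Definitions of the radii}

Fix $\lambda>1$ so close to $1$ that $\eta:=1-\lambda^{-6}\le\eta_0/2$. Set
\[
\ell=6\log\lambda,\qquad \kappa=\tfrac1{16}\min\{\lambda^2-1,\,1/K\}.
\]
The time $t=-1+\eta$ of the flow $g_s$ corresponds to the modified time $s+\ell$.

\begin{defn}\label{def:radii}
A radius $R$ is \textbf{admissible at $s$} if there is an embedding $\varphi:B_R\to M$ such that
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item $[\varphi^*(g_s(-1),f_s(-1))-\bar\ga]_2\le e^{-\kappa R^2}$ on $B_R$;
\item $|\Rm_{g_s}|\le C_0$ on $\varphi(B_R)\times[-1-\eta,-1]$.
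\end{enumerate}
Following \cite{FL}, the \textbf{entropy radius} $\rE(s)\in[0,\infty]$ is defined by
\[
e^{-\rE(s)^2/4}=\delta(s)^2:=W(s+1)-W(s).
\]
\end{defn}

Any radius smaller than an admissible one is admissible. In the closed case $W$ is nondecreasing and nonpositive. So $\rE(s)$ is defined for large $s$ and tends to infinity.

In the next three lemmas, $R$ is large and admissible at $s$, and we write $(g(t),f(t))$ for $(g_s(t),f_s(t))$. By \eqref{eq:pseudo}, condition (b) and Shi's estimates,
\begin{equation}\label{eq:shi}
|\na^k\Rm|\le C_k\qquad\text{on }\varphi(B_{R-2})\times[-1,-1+2\eta].
\end{equation}
We also write $\Phi=\frac{g}{2|t|}-\Ric-\na^2f$ along the flow.

\subsection*{Extension of the comparison region}

\begin{lem}\label{lem:defect}
For all $k\ge0$ and $\sigma\in(0,1)$,
\[
|\na^k\Phi|\le C_{k,\sigma}\,\delta(s)^{1-\sigma}e^{(\frac12+\sigma)f}\qquad\text{on }\varphi(B_{R-4})\times[-1,-1+\eta].
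\]
\end{lem}

\begin{proof}
Only the closed case needs proof. We shrink the region in \eqref{eq:shi} slightly at each use of an interior estimate. The density $v=(4\pi|t|)^{-n/2}e^{-f}$ solves the conjugate heat equation, and it is bounded by (H2). Hence all its derivatives are bounded.

The local gradient estimate \cite[Theorem 10]{EKNT} says that a solution with $0<v\le A$ satisfies $|\na\log v|\le C(1+\log(A/v))$ in the interior of a region where $\Ric$ and $\na\scal$ are bounded. Thus $|\na f|\le C(f+C)$. So for each $\sigma$ there is $r_\sigma>0$ such that $v(\cdot,t)\le Cv(x,t)^{1-\sigma}$ on the ball of radius $r_\sigma$ about $x$.

Interpolation on that ball gives $|\na^kv|\le C_{k,\sigma}v^{1-2\sigma}$. Since $\sigma$ is arbitrary, it follows that
\begin{equation}\label{eq:fder}
|\na^kf|\le C_{k,\sigma}e^{\sigma f}\qquad\text{for all }k\ge1,\ \sigma>0 .
\end{equation}
The evolution equations give the same bounds for time derivatives.

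Consequently, all spacetime derivatives of $e^{-f/2}\Phi$ are bounded. By \eqref{eq:mrf}, its unweighted spacetime $L^2$-norm is at most $C\delta(s)$. Interpolation gives $|\na^k(e^{-f/2}\Phi)|\le C_{k,\sigma}\delta(s)^{1-\sigma}$, and the lemma follows from \eqref{eq:fder}.
\end{proof}

We now let $R\to\infty$ along a sequence, and put $R'=R/\lambda+\sqrt R$.

\begin{lem}\label{lem:metric}
There are $c>0$ and embeddings $\varphi':B_{R-5}\to\varphi(B_{R-4})$, within $Ce^{-\kappa R^2}$ of $\varphi$ in $C^1$, such that for every $k$,
\[
[\varphi'^*g(t)-\bar g(t)]_k\preceq e^{-cR^2}\qquad\text{on }B_{R'}\times[-1,-1+\eta].
\]
\end{lem}

\begin{proof}
We first smooth the chart. For $p\in B_{R-4}$, consider the map
\[
E_p=\exp^{g(-1)}_{\varphi(p)}\circ\, d\varphi_p\circ(\exp_p^{\bar g})^{-1}=\varphi\circ\exp_p^{\varphi^*g(-1)}\circ(\exp_p^{\bar g})^{-1}
\]
on a ball of small fixed radius about $p$. By the first expression and \eqref{eq:shi}, all derivatives of $E_p$ are uniformly bounded. The Christoffel symbols of $\varphi^*g(-1)$ and $\bar g$ differ by at most $Ce^{-\kappa R^2}$ in $C^1$. So by the second expression, $E_p$ is within $Ce^{-\kappa R^2}$ of $\varphi$ in $C^1$.

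Choose a uniformly locally finite net of points $p$, and a subordinate partition of unity with bounded derivatives. Let $\varphi'$ be the Riemannian center of mass of the maps $E_p$ with these weights. Then $\varphi'$ has bounded derivatives of all orders, and it is within $Ce^{-\kappa R^2}$ of $\varphi$ in $C^1$. It is injective on balls of a fixed size and uniformly close to $\varphi$, so it is an embedding of $B_{R-5}$.

Identify $g(t)$ with $\varphi'^*g(t)$. By \eqref{eq:shi} and the flow equation, $g(t)$ is uniformly equivalent to $\bar g$. Moreover, $h=g(t)-\bar g(t)$ is bounded in every $C^k$. At $t=-1$, interpolation gives $[h]_k\preceq e^{-\kappa R^2}$.

Let $A$ and $S$ be the differences of the connections and of the curvature tensors of $g(t)$ and $\bar g(t)$. Subtracting the evolution equations, as in \cite{Kot}, gives
\begin{gather*}
|\partial_th|\le C|S|,\qquad |\partial_tA|\le C(|h|+|A|+|\na S|),\\
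|\partial_tS-\Delta S-\Div\, U|\le C(|h|+|A|+|S|),\qquad |U|\le C(|h|+|A|).
\end{gather*}
Put $u=|h|^2+|A|^2+|S|^2$. For a compactly supported Lipschitz function $\xi$, we integrate by parts and absorb the terms containing $\na S$. This yields
\[
\frac d{dt}\int u\,\xi^2\,dV\le C\int u\,(\xi^2+|\na\xi|^2)\,dV .
\]
Take $\xi=\zeta_{R-5}\exp(-\vartheta R\,d_{\bar g}(\cdot,B_{R'+1}))$ with $\vartheta>0$. Since $u$ is bounded, Gronwall's inequality gives
\[
\int_{B_{R'+1}}u\,dV\preceq e^{C\vartheta^2R^2}\big(e^{-2\kappa R^2}+e^{-2\vartheta(1-1/\lambda)R^2}\big),
\]
where $C$ does not depend on $\vartheta$. For a small fixed $\vartheta$, the right-hand side is $\preceq e^{-2cR^2}$ for some $c>0$. Interpolation completes the proof.
\end{proof}

\begin{lem}\label{lem:potential}
Suppose also that $\lambda^3R\le\rE(s)$. Then, after decreasing $c>0$, we have for every $k$
\[
[\varphi'^*f(t)-\bar f(t)]_k\preceq e^{-cR^2}\qquad\text{on }B_{R'}\times[-1,-1+\eta].
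\]
\end{lem}

\begin{proof}
We omit $\varphi'$ and set $\chi=f(t)-\bar f(t)$. By \eqref{eq:spread}, $\bar f(t)\le\lambda^4R^2/4+o(R^2)$ on the region in question. Also $\delta(s)\le e^{-\lambda^6R^2/8}$. So Lemma \ref{lem:defect} gives
\begin{equation}\label{eq:boot}
|\na^k\Phi|\preceq e^{-(\lambda^6-\lambda^4)R^2/8}\qquad\text{wherever }\chi\le1 .
\end{equation}

The conjugate heat equation implies
\[
\partial_tf=|\na f|^2+\Tr\,\Phi,\qquad \partial_t\,df=\Big(\frac g{|t|}-2\Ric-2\Phi\Big)(\na f)+d\,\Tr\,\Phi .
\]
At the point $\bar p$, this is an ordinary differential system for $(f,df)$. As long as $|\chi|+|d\chi|\le1$ there, it differs from the model system by terms $\preceq e^{-cR^2}$, by Lemma \ref{lem:metric} and \eqref{eq:boot}. The initial values differ by at most $Ce^{-\kappa R^2}$. By Gronwall's inequality and continuity, $(|\chi|+|d\chi|)(\bar p,t)\preceq e^{-cR^2}$ on $[-1,-1+\eta]$.

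Now fix $t$. Subtracting the formulas for the Hessians of $f(t)$ and $\bar f(t)$ gives
\begin{equation}\label{eq:hess}
\na^2_{\bar g(t)}\chi=\frac h{2|t|}-(\Ric_{g(t)}-\Ric_{\bar g(t)})-\Phi+A*df .
\end{equation}
Follow a minimizing $\bar g$-geodesic from $\bar p$ in $B_{R'}$. As long as $|\chi|+|d\chi|\le1$, the right-hand side of \eqref{eq:hess} is $\preceq e^{-cR^2}$. The curve has length $O(R)$, so two integrations give $|\chi|+|d\chi|\preceq e^{-cR^2}$. By continuity, this holds on all of $B_{R'}$. Differentiating \eqref{eq:hess} gives the higher estimates.
\end{proof}

\subsection*{Comparison of the radii}

\begin{prop}\label{prop:step}
There is $R_*$ with the following property. If $R$ is admissible at $s$ and $R_*\le R\le\lambda^{-3}\rE(s)$, then $\lambda R$ is admissible at $s+\ell$. In the closed case, moreover,
\begin{equation}\label{eq:stepW}
|W(s+\ell)-\Theta|\le e^{-(1+1/K)R^2/8}.
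\end{equation}
\end{prop}

\begin{proof}
It suffices to prove the conclusions for all large terms of an arbitrary sequence of such data with $R\to\infty$.

Put $t_1=-1+\eta$, $R_1=\lambda^2R$ and $\omega=e^{-R_1^2/8}$. By \eqref{eq:spread}, $\theta_{t_1}(B_{R'})$ contains $B_{R_1}$. Define $\varphi_1=\varphi'\circ\theta_{t_1}^{-1}$ on $B_{R_1}$, and set
\[
\ga_+=(g_{s+\ell}(-1),f_{s+\ell}(-1)),\qquad \ga_*=\bar\ga+\zeta_{R_1}(\varphi_1^*\ga_+-\bar\ga).
\]
By Lemmas \ref{lem:metric} and \ref{lem:potential}, $\ga_*-\bar\ga\in\cO(e^{-cR^2})$.

Let $B=B_{R_1-C}$ be a ball on which $\zeta_{R_1}=1$. On $B$, Lemmas \ref{lem:defect} and \ref{lem:potential} give $[\Phi(\ga_*)]_k\preceq\omega e^{\bar f/2}$. Together with (R2), this shows that $\Phi(\ga_*)\in\cH(\omega)$.

The set $\varphi_1(B)$ contains the ball of radius $R_1-C'$ about $\varphi_1(\bar p)$. The unit ball about that point has $\nu_{\ga_+}$-measure bounded below. Applying (H3) to $-d(\varphi_1(\bar p),\cdot)$, we see that the mean of the distance function is bounded. Applying (H3) to the distance function itself then gives
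\begin{equation}\label{eq:tail}
\nu_{\ga_+}(M\setminus\varphi_1(B))\preceq\omega^2,\qquad\text{and hence}\qquad |\cV(\ga_*)-1|\preceq\omega^2 .
\end{equation}

Thus Proposition \ref{prop:contr} applies with radius $R_1$. On $B_{\lambda R}$, the chart $\varphi_1\circ\psi$ satisfies
\[
[(\varphi_1\circ\psi)^*\ga_+-\bar\ga]_2\preceq e^{-(\lambda^2-1)(\lambda R)^2/8}+e^{-(\lambda R)^2/(8K)} .
\]
Here $\psi(B_{\lambda R})\subset B$, because $\psi$ moves points by an exponentially small distance. By the choice of $\kappa$, condition (a) of Definition \ref{def:radii} holds for $\lambda R$ at $s+\ell$. Condition (b) follows from \eqref{eq:pseudo}, since $(1+\eta)t_1\ge-1$ and the rescaling decreases curvature.

It remains to prove \eqref{eq:stepW}. Since $w\le0$, we have
\[
W(s+\ell)\le\int_Bw\,d\nu_{\ga_*}.
\]
The last integrand in \eqref{eq:W} is bounded below on $M$, by (H1) and (H2). Therefore
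\[
W(s+\ell)\ge\int_B(\scal+|\na f|^2+f-n)\,d\nu_{\ga_*}-C\,\nu_{\ga_+}(M\setminus\varphi_1(B)).
\]
Both integrals over $B$ differ from $\cW(\ga_*)$ by $\preceq\omega^2$. By \eqref{eq:tail} and Proposition \ref{prop:contr}(ii), we conclude that $|W(s+\ell)-\Theta|\preceq\omega^{1+1/K}$. Since $R_1=\lambda^2R$, this implies \eqref{eq:stepW} for large $R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
Enlarge $R_*$ if necessary. Take $R=3R_*$ and $\ep\le e^{-\kappa R_*^2}$ small. Going backward in time, the diffeomorphisms of the self-similar flow of $(M,g,f)$ decrease $f$. They therefore keep $\varphi(B_{R_*})$ inside $\varphi(B_{2R_*})$, where $|\Rm|\le C_0$. So $R_*$ is admissible at $s=0$.

Since $\rE=\infty$, Proposition \ref{prop:step} shows that $\lambda^jR_*$ is admissible at $j\ell$ for all $j$. Each rescaled time slice is isometric to $(M,g,f)$. We thus obtain embeddings $\varphi_j:B_{\lambda^jR_*}\to M$ with $\varphi_j^*(g,f)\to\bar\ga$.

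Since $f$ is proper, the points $\varphi_j(\bar p)$ stay in a compact set. A subsequence of the $\varphi_j$ converges to a distance-preserving map $\bar M\to M$ that pulls $f$ back to $\bar f$. Its image is open and complete, so the map is onto.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:loja}]
Choose $\lambda$ so that $(1+1/K)\lambda^{-6}\ge2\beta$. Choose $R_0\ge R_*$ so large that $D_0:=e^{-\lambda^6R_0^2/8}$ satisfies
\[
q:=D_0^{2(\lambda^2-1)}\le\min\{\tfrac12,e^{-\ell}\}.
\]
Since the model generates a tangent flow, there is $s_0$ at which $R_0$ is admissible and such that $\delta(s)\le D_0$ for all $s\ge s_0$. Define $s_j$, $D_j$ and $R_j$ by
\[
s_j=s_0+j\ell,\qquad D_{j+1}=\max\{\delta(s_{j+1}),D_j^{\lambda^2}\},\qquad D_j=e^{-\lambda^6R_j^2/8}.
\]
Then $R_0\le R_j\le\lambda^{-3}\rE(s_j)$ and $R_{j+1}\le\lambda R_j$. By Proposition \ref{prop:step} and induction, $R_j$ is admissible at $s_j$ for every $j$. Moreover,
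\begin{equation}\label{eq:disc}
|W(s_{j+1})-\Theta|\le D_j^{2\beta},\qquad D_{j+1}^2\le\delta(s_{j+1})^2+qD_j^2 .
\end{equation}
In particular, $D_j\to0$, $R_j\to\infty$ and $W(s)\nearrow\Theta$. Iterating the second inequality gives
\[
D_j^2\le q^jD_0^2+\sum_{i=1}^jq^{j-i}\delta(s_i)^2\le C\Big(e^{-s_j}+\int_{s_0}^{s_j+1}e^{r-s_j}W'(r)\,dr\Big).
\]
For $s\in[s_{j+1},s_{j+2}]$, the theorem follows from \eqref{eq:disc} and the monotonicity of $W$.
\end{proof}

\section{Strong uniqueness of tangent flows}\label{sec:unique}

We keep the notation of the preceding proof.

\begin{lem}\label{lem:sum}
If $0<\sigma<2\beta-1$, then $\sum_{i\ge j}D_i^{1-\sigma}\le Cj^{-\frac{2\beta-1-\sigma}{2(1-\beta)}}$ for $j\ge1$.
\end{lem}

\begin{proof}
We have $\sum_{i>j}\delta(s_i)^2\le C(\Theta-W(s_{j+1}))$. By \eqref{eq:disc}, the sum $x_j=\sum_{i\ge j}D_i^2$ is finite and satisfies $x_{j+1}\le CD_j^{2\beta}+\frac12x_j$. Therefore
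\[
x_j\le CD_j^{2\beta}=C(x_j-x_{j+1})^\beta .
\]
With $p=1/\beta-1$, this gives $x_{j+1}^{-p}-x_j^{-p}\ge p\,x_j^{-1/\beta}(x_j-x_{j+1})\ge c>0$. Hence $x_j\le Cj^{-\beta/(1-\beta)}$. Finally,
\[
D_i^{1-\sigma}=(x_i-x_{i+1})D_i^{-1-\sigma}\le C\int_{x_{i+1}}^{x_i}x^{-\frac{1+\sigma}{2\beta}}\,dx .
\]
Summing over $i\ge j$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
Given $\alpha$, choose $\beta$ close to $\frac{K+1}{2K}$ and $\sigma$ small, so that $\frac{2\beta-1-\sigma}{2(1-\beta)}\ge\alpha$. Put $m(s)=D_j^{1-\sigma}$ for $s\in[s_j,s_{j+1})$. By Lemma \ref{lem:sum}, $\int_s^\infty m=O(s^{-\alpha})$.

Fix $L$. By Lemma \ref{lem:potential}, the potential at the center of the $j$-th chart stays bounded during the $j$-th step. By (H2) and Lemma \ref{lem:metric}, the sublevel set $\{f\le L\}$ then lies in the region of Lemma \ref{lem:defect} throughout that step, provided $j$ is large. So for large $s$,
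\begin{equation}\label{eq:speed}
|\na^k\Phi(\ga^z(s))|\le C_{k,L}\,m(s)\qquad\text{on }\{f^z(s)\le L\}.
\end{equation}

By \eqref{eq:mrf} and \eqref{eq:speed}, there is $s_L$ with the following property. If $f^z(x,s')\le L+2$ for one $s'\ge s_L$, then $|f^z(x,s)-f^z(x,s')|<1$ for all $s\ge s_L$. Hence the set
\[
\Omega=\{x\in M\mid \liminf_{s\to\infty}f^z(x,s)<\infty\}
\]
is open. Integrating \eqref{eq:mrf}, we find that $\ga^z(s)$ converges on $\Omega$ to a smooth pair $\ga_\infty$. The error is $O(s^{-\alpha})$ in every $C^k$-norm on compact subsets. Moreover, for $s\ge s_L$ all the sets $\{f^z(s)\le L\}$ lie in the compact set $\{f^z(s_L)\le L+1\}\subset\Omega$.

The admissible charts give embeddings $\varphi_j:B_{R_j}\to M$ with $\varphi_j^*\ga^z(s_j)\to\bar\ga$. For large $j$, they map each fixed ball into a fixed compact subset of $\Omega$. So $\varphi_j^*\ga_\infty\to\bar\ga$ locally uniformly. A subsequence converges to a distance-preserving open embedding $\psi:\bar M\to\Omega$ with $\psi^*\ga_\infty=\bar\ga$. The limit $(\Omega,\ga_\infty)$ does not depend on $\alpha$, so one embedding serves for all $\alpha$. This proves the stated estimate.

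It follows that the rescaled flows converge smoothly to the model flow along every sequence $s_i\to\infty$. Since $\bar\nu$ has total mass one, no measure is lost in the limit. Hence every tangent flow at $z$ is generated by the model.
\end{proof}

\section{Application to product geometries}\label{sec:prod}

\subsection*{Products with Euclidean space}

Let $Y$ be a shrinker with bounded curvature that does not split off a line. We denote its objects by $\cL_Y$, $F_Y$ and $\cJ(Y)$. Consider the following condition:
\begin{equation}\tag{P}\label{eq:P}
\int_Y(j+F_Y)|\phi|^2\,d\nu_Y>0\quad\text{whenever } j\in\{1,2,\dots\},\ \ \cL_Y\phi=\tfrac j2\phi,\ \ \Div_f\phi=0,\ \ 0\ne\phi\in L^2 .
\end{equation}

\begin{prop}\label{prop:prod}
If $Y$ is formally rigid and satisfies \eqref{eq:P}, then $Y\times\R^k$ is formally rigid. If also $\cJ(Y)=0$, its order is at most $2$.
\end{prop}

We detect the splitting by eigenfunctions of the drift Laplacian, as in \cite{CM25}. For compact Einstein factors, a radial obstruction to the modes depending on $\R^k$ was obtained in \cite{FLrig}.

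\begin{proof}
\emph{Step 1: eigentensors of the product.} Let $x_1,\dots,x_k$ be the coordinates on $\R^k$, so that $F=F_Y+(|x|^2-2k)/4$. On the components of a tensor with an index in $\R^k$, the operator $\cL$ equals $\Delta_f\le0$. If $b\in\cJ$, these components are parallel. The mixed ones vanish because $Y$ has no parallel vector field, and the remaining ones vanish because $\Div_fb=0$. So $b$ is tangent to $Y$.

Now suppose that $\cL A=\frac12A$ and $\Div_fA=0$. Then $A$ is also tangent to $Y$. Expand $A=\sum H_\mu(x)\phi_\mu$ in orthonormal Hermite polynomials. We have $\cL_Y\phi_\mu=\frac{|\mu|+1}2\phi_\mu$ and $\Div_f\phi_\mu=0$.

If $|\mu|\ne|\mu'|$, then $\phi_\mu\perp\phi_{\mu'}$. If $|\mu|=|\mu'|$, Gaussian integration by parts gives
\[
\int\frac{|x|^2-2k}4H_\mu H_{\mu'}=\frac12\int x\cdot\na(H_\mu H_{\mu'})=|\mu|\,\delta_{\mu\mu'}.
\]
By \eqref{eq:P}, it follows that
\begin{equation}\label{eq:pos}
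\int(1+F)|A|^2\,d\bar\nu=\sum_\mu\int_Y(|\mu|+1+F_Y)|\phi_\mu|^2\,d\nu_Y>0\qquad\text{unless }A=0 .
\end{equation}

\emph{Step 2: formal eigenfunctions.} Let $\ga_\ep=\bar\ga+\ep^m\iota b+\cdots$ be a formal series with coefficients in $\cP$ and $b\in\cJ$. We normalize its mass by adding a formal constant to the potential. In this step, all operators and integrals are those of $\ga_\ep$.

On the product, the kernel of $\Delta_f+\frac12$ on functions is spanned by the $x_i$. Using Lemma \ref{lem:green}, we solve order by order for functions $u=(u_1,\dots,u_k)$ and a constant matrix $\Lambda=O(\ep)$ such that
\[
\Delta_fu=-(\tfrac12+\Lambda)u,\qquad u_i=x_i/\sqrt2+O(\ep^m).
\]
At each order, the coefficient of $\Lambda$ cancels the component in the kernel. Multiplying $u$ by the inverse square root of its Gram matrix, we may assume $\int u_iu_j=\delta_{ij}$. Then $\Lambda$ is symmetric. We claim that
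\begin{equation}\label{eq:claim}
\Phi(\ga_\ep)=O(\ep^{2l+1})\quad\Longrightarrow\quad\na^2u=O(\ep^{l+1}).
\end{equation}

Suppose instead that $\na^2u_i=\ep^rA_i+O(\ep^{r+1})$, where $1\le r\le l$ and some $A_i\ne0$. We compute modulo $\ep^{2r+1}$. Then $\ga_\ep$ satisfies the shrinker equation, the identities \eqref{eq:comm}, and $\Delta_fF=-F$ with $F=f-\int f$.

The integrated Bochner formula gives $\int\la\na^2u_i,\na^2u_j\ra=(\frac12\Lambda+\Lambda^2)_{ij}$. Hence $\Lambda=O(\ep^{2r})$ and
\begin{equation}\label{eq:b1}
\sum_i\int|\na^2u_i|^2=\tfrac12\Tr\,\Lambda .
\end{equation}
By \eqref{eq:comm}, $\cL\na^2u=(\frac12-\Lambda)\na^2u$ and $\Div_f\na^2u=-\Lambda\na u$. Taking the coefficients of $\ep^r$, we see that each $A_i$ satisfies the hypotheses of \eqref{eq:pos}.

Next, we use the identities
\begin{align*}
\tfrac12\Delta_f|u|^2&=\sum_i|\na u_i|^2-\tfrac12|u|^2-\sum_{i,j}\Lambda_{ij}u_iu_j,\\
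\tfrac12\Delta_f\sum_i|\na u_i|^2&=\sum_i|\na^2u_i|^2-\sum_{i,j}\Lambda_{ij}\la\na u_i,\na u_j\ra .
\end{align*}
Multiply both by $F$ and integrate. At $\ep=0$ we have $\int Fu_iu_j=\delta_{ij}$ and $\int F\la\na u_i,\na u_j\ra=0$. The first identity therefore gives $\sum_i\int F|\na u_i|^2=\Tr\,\Lambda$. The second then gives
\begin{equation}\label{eq:b2}
\sum_i\int F|\na^2u_i|^2=-\tfrac12\Tr\,\Lambda .
\end{equation}
Adding \eqref{eq:b1} and \eqref{eq:b2}, we obtain $\sum_i\int(1+F)|A_i|^2\,d\bar\nu=0$. This contradicts \eqref{eq:pos} and proves \eqref{eq:claim}.

\emph{Step 3: conclusion.} Suppose that $\Phi(\ga_\ep)=O(\ep^{2m+1})$, and let $u_{i,m}$ be the coefficient of $\ep^m$ in $u_i$. Since $b$ is tangent to $Y$, the coefficient of $\ep^m$ in $\na^2u_i$ is
\[
\na^2u_{i,m}+\frac1{2\sqrt2}\,\partial_{x_i}b .
\]
It vanishes by \eqref{eq:claim}. The tensor $\partial_{x_i}b$ is $\Div_f$-free, so it is orthogonal to Hessians. Hence $\partial_{x_i}b=0$ for all $i$, that is, $b\in\cJ(Y)$. Taking $m=1$, we see that if $\cJ(Y)=0$, then every $b\ne0$ is obstructed at second order.

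Finally, suppose that $\ga_\ep$ is a nontrivial formal deformation. By \eqref{eq:claim}, the fields $\na u_i$ are parallel to all orders. The equations $u=0$ define a formal graph $x=O(\ep^m)$ over $Y$, with coefficients in $\cP$. This graph is totally geodesic, and $\Rm(\na u_i,\cdot)=0$. By the Gauss equation, the induced pair on $Y$ solves the shrinker equation. Its first nonconstant term is $\ep^m\iota b$, which contradicts the formal rigidity of $Y$.
\end{proof}

\subsection*{Products with the FIK shrinker}

Call a shrinker \textbf{strictly stable} if $\cL$ is negative definite on the $\Div_f$-free tensors orthogonal to $\Ric$. Recall that $\cL\Ric=\Ric$ and $\Div_f\Ric=0$. Round spheres are strictly stable, and Naff--Ozuch \cite[Theorem 1]{NO} proved that $\FIK$ is strictly stable.

We need the following description from \cite{FIK}. The shrinker $\FIK$ is a $U(2)$-invariant, asymptotically conical K\"ahler metric on the blow-up of $\mathbb C^2$ at the origin. It does not split off a line. The field $\na f$ is $1/\sqrt2$ times the Euler field.

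Let $\tau\in[1,\infty)$ be the area of the base $\mathbb{CP}^1$ of a $U(2)$-orbit, divided by the area of the exceptional curve. It is a multiple of a moment map of the Hopf action. The weighted measure pushes forward to a multiple of $\tau e^{-\sqrt2\tau}d\tau$, and
\begin{equation}\label{eq:fikF}
F=\sqrt2\,(\tau-2)\ge-\sqrt2 .
\end{equation}
The moment maps of $SU(2)$ are the functions $\tau\xi$, where $\xi$ is a first spherical harmonic on $\mathbb{CP}^1$.

\begin{lem}\label{lem:fik}
If $u\ne0$ is a real $L^2$ solution of $\Delta_fu=-u$ on $\FIK$, then $\int Fu^2\,d\nu>0$.
\end{lem}

\begin{proof}
The Killing field $Z=J\na f$ acts skew-symmetrically on this eigenspace. Let $v\neq0$ be a complex eigenfunction in it with $Zv=i\varrho v$. After conjugating $v$ if necessary, we have $2\bar\partial_f^*\bar\partial v=(1-|\varrho|)v$.

We use the weighted Bochner--Kodaira formula \cite[Section 2.4]{Fut}, whose integrations by parts are justified by Lemma \ref{lem:green}. It shows that an eigenvalue of $2\bar\partial_f^*\bar\partial$ is either $0$ or at least $1$. In the first case $v$ is holomorphic, and if the eigenvalue equals $1$, then $\na^{1,0}v$ is holomorphic.

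A holomorphic $v$ descends to $\mathbb C^2$ and satisfies $\la\na f,\na v\ra=v$. It would be homogeneous of degree $\sqrt2$, which is impossible. Hence $\varrho=0$ on the whole eigenspace.

So $J\na u$ is a holomorphic Killing field that commutes with the Hopf action. It is therefore linear on $\mathbb C^2$. The isometries in $GL(2,\mathbb C)$ preserve the exceptional curve, so they form a compact group containing $U(2)$. This group must be $U(2)$. Since $u$ has mean zero, $u=aF+\tau\xi$ for some $a$ and $\xi$.

The cross term integrates to zero over $\mathbb{CP}^1$, so $\int Fu^2=a^2\int F^3+\int F\tau^2\xi^2$. The lemma now follows from
\begin{gather*}
\int_1^\infty(\tau-2)^3\,\tau e^{-\sqrt2\tau}d\tau=e^{-\sqrt2}\Big(\frac5{\sqrt2}-2\Big)>0,\\
\int_1^\infty(\tau-2)\tau^2\,\tau e^{-\sqrt2\tau}d\tau=\int_1^\infty(\tau-2)(\tau^2-4)\,\tau e^{-\sqrt2\tau}d\tau>0 .\qedhere
\end{gather*}
\end{proof}

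\begin{proof}[Proof of Theorem \ref{thm:fik}]
\emph{The case $\FIK\times\R^k$.} By strict stability, $\cJ(\FIK)=0$, and the only tensors occurring in \eqref{eq:P} are multiples of $\Ric$, with $j=2$. So \eqref{eq:P} holds by \eqref{eq:fikF}, and Proposition \ref{prop:prod} applies. The order is exactly $2$, because $(x_1^2-2)\Ric\in\cJ$.

\emph{The case $Y=\FIK\times S^m$.} By \eqref{eq:comm}, every eigentensor of $\cL$ is the sum of a $\Div_f$-free eigentensor and a Lie derivative $L_Vg$, where $V$ is an eigenfield of $\cA$ with the same eigenvalue. On both factors $\cA<\frac12$. So on each factor, the eigentensors with nonnegative eigenvalue are spanned by $\Ric$ and by Lie derivatives with eigenvalue less than $\frac12$. Also, the nonzero eigenvalues of $-\Delta_f$ on functions exceed $\frac12$ on each factor.

We separate variables on $Y$. The operator $\cL$ is negative on mixed tensors. So its eigentensors with nonnegative eigenvalue are spanned by the following:
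\begin{itemize}
\item $\Ric_{\FIK}$ and $g_{S^m}$, with eigenvalue $1$;
\item Lie derivatives, with eigenvalue less than $\frac12$;
\item $u\,g_{S^m}$ and $v\,\Ric_{\FIK}$, with eigenvalue $1-\mu<\frac12$. Here $u$ and $v$ are nonconstant eigenfunctions of $-\Delta_f$, with eigenvalue $\mu$, on $\FIK$ and on $S^m$ respectively.
\end{itemize}
In particular, $Y$ satisfies \eqref{eq:P}, again by \eqref{eq:fikF}. For $m\ge3$, the first two nonzero eigenvalues on $S^m$ are $\frac m{2(m-1)}<1$ and $\frac{m+1}{m-1}>1$. Hence
\[
\cJ(Y)=\{u\,g_{S^m}\mid u\in L^2(\FIK),\ \Delta_fu=-u\}.
\]

Suppose that $b=2u\,g_{S^m}$ is not obstructed at second order. The equation for $\ga_2$ is affine and $O(m+1)$-invariant, so we may average $\ga_2$ over this group. Modulo $\ep^3$, the deformation is then a warped product $g_\ep+e^{2\phi}g_{S^m}$ with potential $f_\ep$, where
\[
\phi=\ep u+\ep^2\phi_2,\qquad g_\ep=g_{\FIK}+O(\ep^2),\qquad f_\ep-m\phi=f_Y+O(\ep^2).
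\]
The spherical component of the shrinker equation is
\[
\Delta\phi-\la\na(f_\ep-m\phi),\na\phi\ra=\tfrac12(e^{-2\phi}-1).
\]
At order $\ep^2$ it reads $(\Delta_f+1)\phi_2=u^2$. Pairing with $F$ gives $\int Fu^2=0$, so $u=0$ by Lemma \ref{lem:fik}. Thus $Y$ is formally rigid. Its order is $2$, because $F\,g_{S^m}\in\cJ(Y)$.

\emph{The case $\FIK\times S^m\times\R^k$.} We have just shown that $Y=\FIK\times S^m$ is formally rigid and satisfies \eqref{eq:P}. It does not split off a line, so Proposition \ref{prop:prod} applies.
\end{proof}

\end{document}
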